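\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\mathrm d}
\newcommand{\en}{\mathfrak e}
\newcommand{\uphi}{\underline{\phi}}
\newcommand{\uA}{\underline{A}}
\newcommand{\uD}{\underline{D}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Inelasticity of vortex collisions]{Inelasticity of vortex collisions\\ in the abelian Yang--Mills--Higgs model}
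\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the collision of two stable vortices in the $(1+2)$-dimensional abelian Yang--Mills--Higgs model is never elastic if the coupling satisfies $0<\lambda<4$. This range contains the whole type~I regime, the self-dual case, and part of the type~II regime. The speed, the impact parameter, and the signs of the degrees are arbitrary. More precisely, a solution which is exponentially close to two freely moving vortices in the distant past sends a positive amount of energy sideways, at no less than an explicit speed. Nothing is assumed about its future. For vortices of degree $\pm1$, it follows that the final state cannot consist of vortices alone, whatever their number. The proof is non-perturbative and uses no numerics. Absence of radiation forces an amplitude to vanish on the complexified mass shell, while a resonance between the exponential tails of the two vortices makes the same amplitude unbounded.
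\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The model}
Let $\phi$ be a complex field and $A$ a real $1$-form on $\R^{1+2}$, with metric $g=\mathrm{diag}[-1,1,1]$ and $\Box=\partial^\mu\partial_\mu$. Put
\[
 D_\mu=\partial_\mu-iA_\mu,\qquad F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu,\qquad s=\tfrac12(1-|\phi|^2),\qquad J_\mu=\Im(\overline\phi D_\mu\phi).
\]
The abelian Yang--Mills--Higgs equations with coupling $\lambda>0$ read
\begin{equation}\label{eq:YMH}
 D^\mu D_\mu\phi+\lambda s\phi=0,\qquad \partial^\mu F_{\mu\nu}+J_\nu=0 .
\end{equation}
They are gauge and Poincar\'e invariant. Near the vacuum the Higgs field has mass $\sqrt\lambda$ and the gauge field has mass $1$. We write
\[
 m:=\min(1,\sqrt\lambda).
\]
The stress tensor
\begin{equation}\label{eq:T}
 T_{\mu\nu}=\Re(\overline{D_\mu\phi}D_\nu\phi)+F_{\mu\alpha}F_\nu{}^\alpha-g_{\mu\nu}\Bigl(\tfrac12\overline{D^\alpha\phi}D_\alpha\phi+\tfrac14F^{\alpha\beta}F_{\alpha\beta}+\tfrac\lambda2s^2\Bigr)
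\end{equation}
is divergence free, and $\en:=T^{00}$ is the energy density. Energy travels with speed at most one: the energy in a set at time $t$ does not exceed the energy in its $|t-t'|$-neighborhood at time $t'$.

By a \emph{solution} we mean a smooth solution on $\R^{1+2}$ for which $s$, $F$, $D\phi$ and all their covariant derivatives lie in $L^\infty_{\rm loc}(\R;L^2(\R^2))$. Regular finite energy data of any degree generate global solutions, by a theorem of Burzlaff and Moncrief~\cite{BM}.

\subsection{Static solutions}
A \emph{vortex} of degree $d\in\mathbb Z\setminus\{0\}$ is a static solution
\[
 \phi=U(r)e^{id\theta},\qquad A=a(r)\,\ud\theta,
\]
which minimizes the energy among fields of this form. The functions $U$ and $a/d$ increase from $0$ to $1$, see \cite{Pl,BC}. We denote its energy by $M_d$. Then $M_d\ge M_1=M_{-1}$, because $(U,a/d)$ is a competitor of degree one. Boosted to speed $v$, the vortex has energy $(1-v^2)^{-1/2}M_d$.

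We call the vortex \emph{stable} if $|d|=1$ or $\lambda\le1$. In these cases the Hessian of the static energy at the vortex is nonnegative on all perturbations. This is due to Gustafson and Sigal~\cite{GS}, and for $\lambda=1$ it follows from the Bogomolny bound~\cite{JT}. No other spectral information will be needed.

\subsection{Incoming pairs of vortices}
Two distinct velocities can be brought to the form $(v_1,0)=(v,0)$ and $(v_2,0)=(-v,0)$, with $0<v<1$, by a Lorentz transformation. Set $\gamma=(1-v^2)^{-1/2}$. For $j=1,2$, let $(\phi^{(j)},A^{(j)})$ be a stable vortex of degree $d_j$, boosted to velocity $(v_j,0)$ and centered at an arbitrary point $y_j\in\R^2$ at time zero. Their superposition is
\[
 \uphi=\phi^{(1)}\phi^{(2)},\qquad \uA=A^{(1)}+A^{(2)} .
\]
Given a complex function $\eta$ and a $1$-form $\alpha$, we write $z=(\eta,\alpha)$ and $\uD_\mu z=((\partial_\mu-i\uA_\mu)\eta,\partial_\mu\alpha)$, and we set
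\[
 \|z\|_{k,\sigma}:=\sup_{t\le -T}e^{\sigma|t|}\sum_{j\le k}\|\uD^jz(t)\|_{L^2(\R^2)} .
\]

\begin{definition}\label{def:in}
A solution is an \emph{incoming pair} if there are $\varepsilon,T>0$ and a gauge on $\{t\le-T\}$ in which $\|(\phi-\uphi,A-\uA)\|_{k,\varepsilon}<\infty$ for all $k$.
\end{definition}

\subsection{Results: Radiation emitted in a collision}
According to the soliton resolution conjecture, an incoming pair should split into vortices and radiation as $t\to+\infty$. The basic question about the collision is whether the radiation can be absent. For a unit vector $e\in\R^2$, define the \emph{front speed}
\[
 c_+(e):=\inf\Bigl\{c\in\R:\ \liminf_{t\to+\infty}\int_{x\cdot e\ge ct}\en(t,x)\,\ud x=0\Bigr\}.
\]
Thus, if $c<c_+(e)$, the half-plane $\{x\cdot e\ge ct\}$ contains at least a fixed positive amount of energy at all large times.

\begin{theorem}[Collisions radiate]\label{thm:main}
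Let $\lambda>0$, $0<v<1$, $y_1,y_2\in\R^2$, and fix two stable vortices. Then an incoming pair exists, and every incoming pair has the following properties.
\begin{itemize}
\item[(i)] $c_+(e)\ge v|e_1|$ for every unit vector $e=(e_1,e_2)$.
\item[(ii)] If $\lambda<4$, then
\[
 c_+\bigl((0,\pm1)\bigr)\ \ge\ c_*:=\frac{v\sqrt{4m^2-\lambda}}{\sqrt{\lambda+v^2(4m^2-\lambda)}}\ >\ 0 .
\]
For $\lambda\le1$ one has $c_*=\sqrt3\,v/\sqrt{1+3v^2}$.
\end{itemize}
\end{theorem}

Call a measure a \emph{final state} if it is the weak limit of $t_n^2\,\en(t_n,t_n\xi)\,\ud\xi$ along some sequence $t_n\to+\infty$. It records how the energy is distributed over the velocities $|\xi|\le1$. If a solution approaches, in the energy norm, a superposition of finitely many vortices with velocities $\xi_k$, then its final state is
\begin{equation}\label{eq:pure}
 \sum_k(1-|\xi_k|^2)^{-1/2}M_{d'_k}\,\delta_{\xi_k}.
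\end{equation}

\begin{corollary}[Inelasticity]\label{cor:main}
Let $0<\lambda<4$.
\begin{itemize}
\item[(i)] No final state of an incoming pair is supported on a line. In particular, the solution does not approach one vortex or two vortices as $t\to+\infty$, even along a sequence of times.
\item[(ii)] If $|d_1|=|d_2|=1$, then no final state has the form \eqref{eq:pure}, for any number of vortices of any degrees.
\end{itemize}
\end{corollary}

\begin{rem}
Part (ii) of the corollary covers vortex--vortex and vortex--antivortex collisions, including energies at which new pairs could be created. The results have the following limits.
\begin{enumerate}
\item Exponential convergence as $t\to-\infty$ is part of Definition~\ref{def:in}. It is only in the future that no rate is required.
\item For $\lambda\ge4$ and $|d_1|=|d_2|=1$, the proof shows that a final state \eqref{eq:pure} must consist of exactly two vortices with velocities $(\pm v,0)$. We do not exclude this one possibility.
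\item The argument gives no lower bound for the amount of radiated energy, and it does not treat three or more incoming vortices.
\end{enumerate}
\end{rem}

\subsection{Previous results}

\subsubsection*{Gauged theories}
The static theory is developed in the book of Jaffe and Taubes~\cite{JT}. L\"uhrmann, Palacios, Pusateri, Schlag, and Shahshahani~\cite{LPPSS1,LPPSS3} recently proved that the self-dual vortex of degree one is asymptotically stable under small equivariant perturbations. There, radiation is produced by an internal mode, and the relevant coefficient is shown to be nonzero by interval arithmetic. The paper~\cite{LPPSS1} also singles out the interaction of several vortices, as a part of the soliton resolution problem. This was the starting point of the present work.

Earlier rigorous descriptions of the motion of several vortices are perturbative. Manton's geodesic approximation~\cite{Ma} describes slow self-dual vortices by a conservative system, whose scattering was computed by Samols~\cite{Sa}. Stuart~\cite{St} justified it on long finite time intervals. Gustafson and Sigal~\cite{GS2} derived effective equations for widely separated vortices. These approximations do not decide whether energy is lost. Collisions at higher speed, and collisions of excited vortices, have been simulated numerically, see for instance \cite{MRS,KRW}. We are not aware of an earlier proof of inelasticity for any vortex collision.

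\subsubsection*{Non-gauged theories}
Martel and Merle proved inelasticity for the quartic gKdV equation, first for very different and for nearly equal speeds~\cite{MM1,MM2}, and then for an explicit range of speeds~\cite{MM3}. See also Mu\~noz~\cite{Mu} and the recent preprint~\cite{KdV}. From~\cite{MM3} we take the general strategy: purity in the future implies spatial decay, and this is incompatible with a tail generated in the past. The closest relativistic result is~\cite{MM4}, on the energy critical wave equation in five dimensions. It relies on channels of energy at the speed of light, which are absent for massive fields. Inelasticity is also a key step in the proof of radial soliton resolution by Duyckaerts, Kenig, and Merle~\cite{DKM}. Exponentially convergent multi-solitons of scalar Klein--Gordon equations were constructed by C\^ote and Mu\~noz~\cite{CM}, and our construction of incoming pairs is of the same kind.

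\subsubsection*{Analyticity and resonance of tails}
In quantum field theory, Aks~\cite{Aks} used analyticity to show that scattering implies particle production. Theorem~\ref{thm:main} may be viewed as a classical counterpart. Resonances between the exponential tails of line solitons were found by Miles~\cite{Mi} and by Newell and Redekopp~\cite{NR}. On the technical side, Lemma~\ref{lem:barrier} is inspired by Graf's convex functions in $N$-body scattering~\cite{Gr}, and the passage to exponential decay by the method of Froese and Herbst~\cite{FH}. Lemma~\ref{lem:poly} combines a modified energy with Strichartz estimates, as in~\cite{PTV}.

\section{Overview}

We make no attempt to describe the collision itself. The proof is by contradiction, and proceeds in the order
\[
 \begin{matrix}\text{no energy in a}\\ \text{moving half-plane}\end{matrix}
 \ \Longrightarrow\
 \begin{matrix}\text{exponential}\\ \text{decay there}\end{matrix}
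 \ \Longrightarrow\
 \begin{matrix}\text{the radiation}\\ \text{amplitude vanishes}\end{matrix}
 \ \Longrightarrow\ \text{contradiction}.
\]

\subsection{The incoming solution}
The gauge invariant fields $u=(s,F)$ solve Klein--Gordon equations with a quadratic source $N$. Let $f$ be $N$ minus the sources of the two free vortices. In Section~\ref{sec:in} we show that $f$ decays in the past at almost the rate of the overlap of the two tails. We also show that it grows at most polynomially in the future.

\subsection{Half-planes without radiation}
Suppose that the energy in $\{x\cdot e\ge ct\}$ tends to zero along a sequence of times. The energy density, integrated twice in the direction $e$, is almost a convex function of $(t,x\cdot e)$ wherever the field is small. At a point where this function is touched from above by a slowly varying barrier, the field is automatically small. In Section~\ref{sec:silent} this maximum principle gives rapid decay, and a Carleman estimate improves it to exponential decay.

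\subsection{The radiation amplitude and its singularities}
In Section~\ref{sec:amp} we deduce that $\int e^{b(X)}f(X)\,\ud X=0$ for an explicit family of real covectors $b$ with $b\cdot b$ equal to the square of the mass. In Section~\ref{sec:proof} we let $b$ approach the boundary of this family. The product of the two tails behaves like $e^{-m(r_1+r_2)}$, where $r_j$ is the distance to the $j$th vortex in its rest frame. It resonates with the Higgs field where the gradient of $m(r_1+r_2)$ has length $\sqrt\lambda$. For slow vortices and $\lambda\le1$, these are the points from which the two vortices are seen at an angle of $120^\circ$. The resonance makes the integral diverge.

\subsection{Conventions}
Points of spacetime are $X=(t,x)$, and $|X|$ is the Euclidean norm. For covectors, $b\cdot b'$ is the Minkowski product, and $e^b$ is the function $X\mapsto e^{b(X)}$. A function $h$ \emph{decays exponentially} on a set if there is $\varepsilon>0$ such that $|\partial^kh|\lesssim_k e^{-\varepsilon|X|}$ there for all $k$. Constants may depend on the solution. We put
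\[
 V_j=(1,v_j,0),\qquad \varrho_j(X)=\sqrt{\gamma^2(x_1-v_jt)^2+x_2^2},\qquad \varrho=m(\varrho_1+\varrho_2),\qquad \sigma_*=2\gamma vm .
\]
Then $r_j=\varrho_j(t,x-y_j)=\varrho_j+O(1)$. The function $\varrho$ is a norm on $\R^3$, with $\varrho(X)\ge\sigma_*|t|$ and $\varrho(V_j)=\sigma_*$.

\section{The incoming solution}\label{sec:in}

\subsection{Gauge invariant equations and the vortex tails}
Let $u=(s,F_{01},F_{02},F_{12})$ and $P=\Box-\mathrm{diag}(\lambda,1,1,1)$. Differentiating \eqref{eq:YMH} gives $Pu=-N$, where
\begin{equation}\label{eq:N}
 N^s=2\lambda s^2+\overline{D^\mu\phi}D_\mu\phi,\qquad N^F_{\alpha\beta}=2sF_{\alpha\beta}+2\Im(\overline{D_\alpha\phi}D_\beta\phi).
\end{equation}
Since $\overline\phi D_\mu\phi=-\partial_\mu s+iJ_\mu$ and $J_\mu=-\partial^\nu F_{\nu\mu}$, we have $N=\cN[u]$ wherever $s<\frac12$. Here $\cN$ is a smooth function of $(u,\partial u)$ which vanishes to second order at the origin. In particular,
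\begin{equation}\label{eq:Ns}
 \cN^s[u]=2\lambda s^2+\frac{\ud s\cdot\ud s+J\cdot J}{1-2s}.
\end{equation}
Let $u_j$ and $N_j$ denote these quantities for the $j$th free vortex, on all of $\R^{1+2}$. We set
\[
 w:=u-u_1-u_2,\qquad f:=N-N_1-N_2,\qquad\text{so that}\quad Pw=-f .
\]

\begin{lem}\label{lem:tails}
For a vortex at rest, $s$, $F$, $D\phi$ and all their covariant derivatives are $O(e^{-mr})$. The functions $N^s$ and $N^F_{12}/d$ are positive for $r>0$. With $K(r)=r^{-1/2}e^{-mr}$ one has, as $r\to\infty$,
\[
 s=(\kappa+o(1))K,\qquad \partial_rs=-m(\kappa+o(1))K,\qquad J=(\mu+o(1))K\,r\,\ud\theta .
\]
Here $\kappa\ne0$ if and only if $\lambda\le1$, and $\mu\ne0$ if and only if $\lambda\ge1$.
\end{lem}

\begin{proof}
The signs follow from \eqref{eq:N}, since $rN^F_{12}=2sa'+2UU'(d-a)$. By \cite[Chapter~III.8]{JT}, the fields $s$, $F$, $D\phi$ are $O(e^{-m'r})$ for every $m'<m$. Hence the right-hand sides of
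\[
 (-\Delta+\lambda)s=N^s,\qquad (-\Delta+1)F_{12}=N^F_{12}
\]
are $O(e^{-3mr/2})$. Convolve with the Green's function $\frac1{2\pi}K_0(Mr)$, where $M$ is the mass in the equation. If $M>m$, the solution and its gradient are $o(K)$. If $M=m$, dominated convergence shows that the solution and its radial derivative are asymptotic to $cK$ and $-mcK$. The constant $c$ is a positive multiple of the integral of $e^{mx_1}$ against the right-hand side, so it is nonzero. Finally, $J=-(\partial_rF_{12})\,r\,\ud\theta$, and higher derivatives are bounded by elliptic regularity.
\end{proof}

\subsection{Existence and the rate of convergence}
Write $(\phi,A)=(\uphi+\eta,\uA+\alpha)$ and $z=(\eta,\alpha)$. With $\Gamma:=\partial^\mu\alpha_\mu-\Im(\overline{\uphi}\eta)$, consider the system
\begin{equation}\label{eq:fixed}
 D^\mu D_\mu\phi+\lambda s\phi+i\Gamma\phi=0,\qquad \partial^\mu F_{\mu\nu}+J_\nu+\partial_\nu\Gamma=0 .
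\end{equation}
The condition $\Gamma=0$ is a spacetime version of the gauge in~\cite{St}. Expanded in $z$, the system \eqref{eq:fixed} becomes
\begin{equation}\label{eq:z}
 \cL z:=\uD^\mu\uD_\mu z-\cV z=R+\mathcal Q(z,\uD z).
\end{equation}
Here $\mathcal Q$ is a polynomial without constant or linear terms, whose coefficients are bounded together with their covariant derivatives, and
\[
 \cV z=\Bigl(-\lambda\underline s\eta+\lambda\Re(\overline\uphi\eta)\uphi+i\Im(\overline\uphi\eta)\uphi+2i\alpha^\mu\uD_\mu\uphi,\ \ |\uphi|^2\alpha_\nu-2\Im(\overline\eta\,\uD_\nu\uphi)\Bigr).
\]
The error of the superposition is
\[
 R=\bigl(2\lambda s_1s_2\uphi-2D^\mu\phi^{(1)}D_\mu\phi^{(2)},\ 2s_2J^{(1)}+2s_1J^{(2)}\bigr).
\]
By Lemma~\ref{lem:tails}, $R$ and its derivatives are $O(e^{-\varrho})$. Thus $\|R\|_{k,\sigma}<\infty$ for all $k$ and all $\sigma<\sigma_*$.

\begin{lem}\label{lem:lin}
Let $\sigma>0$, and let $T$ be large depending on $\sigma$. If $\|h\|_{k,\sigma}<\infty$, then $\cL z=h$ has a solution with $\|z\|_{k+1,\sigma}\le C_{k,\sigma}\|h\|_{k,\sigma}$. It is the only solution with $\|z\|_{1,\varepsilon}<\infty$ for some $\varepsilon>0$. The same statements hold for the scalar operator $\Box-|\uphi|^2$.
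\end{lem}

\begin{proof}
Let $\beta=\beta(x_1/t)\in[-v,v]$ be smooth and equal to $\pm v$ for $\pm x_1/t\ge v/2$, and put $V=\partial_t+\beta\partial_1$. We use the positive definite norm $|z|^2=|\eta|^2+\alpha\cdot\alpha+2\alpha(V)^2/(1-\beta^2)$. For $\delta>0$, set
\[
 H=\int_{\R^2}|\uD_Vz|^2+(1-\beta^2)|\uD_1z|^2+|\uD_2z|^2+\langle\cV z,z\rangle+\delta^2|z|^2\,\ud x .
\]
In the half-plane $v_jx_1/t\ge v^2/2$, the coefficients agree with those of the $j$th vortex, up to a gauge transformation and errors that are exponentially small as $t\to-\infty$. In the rest frame of that vortex, $|z|$ is the Euclidean norm, $\cV$ is symmetric, and $\alpha_0$ decouples. In the spatial coordinates of this frame, the three middle terms of $H$ integrate to $\gamma^{-1}$ times
\[
 E''(\eta,\alpha_1,\alpha_2)+\int\bigl(\partial_1\alpha_1+\partial_2\alpha_2-\Im(\overline{\phi^{(j)}}\eta)\bigr)^2+|\nabla\alpha_0|^2+|\phi^{(j)}|^2\alpha_0^2\ \ge0,
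\]
where $E''$ is the Hessian of the static energy. At distance $\gtrsim|t|$ from both vortices, $\cV$ is exponentially close to the symmetric positive map $z\mapsto(\lambda\Re(\overline\uphi\eta)\uphi+i\Im(\overline\uphi\eta)\uphi,\alpha)$. A quadratic partition of unity in the variable $x_1/t$ therefore gives
\[
 H\ge\|\uD_Vz\|_2^2+\delta^2\|z\|_2^2-o(1)\bigl(\|\uD z\|_2^2+\|z\|_2^2\bigr).
\]
Since $\cV$ is bounded, it follows that $H\simeq_\delta\|\uD z\|_2^2+\|z\|_2^2$ for large $|t|$.

Now pair the equation with $\uD_Vz$. The error terms contain one of $\partial\beta$, $V^\mu\underline F_{\mu\nu}$, $\uD_V\cV$, or the antisymmetric part of $\cV$. By the preceding description, all of these tend to zero uniformly. Since $2\delta^2|\langle z,\uD_Vz\rangle|\le\delta(|\uD_Vz|^2+\delta^2|z|^2)$, we obtain
\[
 \Bigl|\frac{\ud}{\ud t}\sqrt H\Bigr|\le\delta\sqrt H+C_\delta\|h(t)\|_2\qquad\text{for }t\le-T(\delta).
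\]
The choice $\delta<\varepsilon$ proves uniqueness. For existence take $\delta=\sigma/2$, cut off $h$ for $t\le-n$, solve forward from zero data, and let $n\to\infty$. This proves the case $k=0$. The commutator $[\uD_\mu,\cL]$ is of first order with bounded coefficients, so the general case follows by induction. The scalar operator is treated in the same way as the component $\alpha_0$.
\end{proof}

\begin{prop}\label{prop:in}
An incoming pair exists. For every incoming pair, every $\sigma<\sigma_*$, and every $k$,
\begin{equation}\label{eq:past}
 |\partial^kw|+|\partial^kf|\lesssim e^{-\sigma|t|},\qquad t\le0 .
\end{equation}
Moreover, there is $\varepsilon>0$ such that
\begin{equation}\label{eq:ext}
 \int_{|x|\ge L}\en(t,x)\,\ud x\lesssim e^{-\varepsilon(L-t)},\qquad t\in\R,\quad L\ge|t| .
\end{equation}
\end{prop}

\begin{proof}
For large $T$, Lemma~\ref{lem:lin} and a contraction in $\|\cdot\|_{3,\sigma}$ give a solution of \eqref{eq:z} on $\{t\le-T\}$. For each $k\ge3$ the same argument works in $\|\cdot\|_{k,\sigma}$, with a larger $T$. By uniqueness and persistence of regularity, all these norms are finite. The divergence of the second equation in \eqref{eq:fixed}, combined with the first, gives $(\Box-|\uphi|^2)\Gamma=(|\phi|^2-|\uphi|^2)\Gamma$. Hence $\Gamma=0$ by Lemma~\ref{lem:lin}. We have thus solved \eqref{eq:YMH}, and the solution extends globally by~\cite{BM}.

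Next, take any incoming pair. The field $(e^{i\chi}\phi,A+\ud\chi)$ satisfies $\Gamma=0$ provided that
\[
 (\Box-|\uphi|^2)\chi=-\partial^\mu\alpha_\mu+|\uphi|^2(\sin\chi-\chi)+\Im(\overline\uphi e^{i\chi}\eta).
\]
The same contraction argument yields a solution with $\|\chi\|_{k,\varepsilon}<\infty$ for all $k$. We may therefore assume that \eqref{eq:z} holds. If $z$ decays at rate $\varepsilon$, then $\mathcal Q$ decays at rate $2\varepsilon$. Finitely many applications of Lemma~\ref{lem:lin} give $\|z\|_{k,\sigma}<\infty$ for all $\sigma<\sigma_*$. For the superposition itself, $w$, $f$ and their derivatives are $O(e^{-\varrho})$. So \eqref{eq:past} follows by Sobolev embedding.

In particular, the energy in $\{|x|\ge\tau\}$ at time $-\tau$ is exponentially small in $\tau$. Take $\tau=(L-t)/2$ and use finite speed of propagation to obtain \eqref{eq:ext}.
\end{proof}

\subsection{Polynomial bounds in the future}

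\begin{lem}\label{lem:poly}
For any solution and any $k\ge1$, the function $\cX_k(t):=1+\sum_{j\le k}\|D^j(D\phi,F)(t)\|_{L^2}$ grows at most polynomially as $t\to+\infty$.
\end{lem}

\begin{proof}
By the diamagnetic inequality, the energy bounds $|\phi|-1$ in $H^1$, and hence in $L^p$ for $2\le p<\infty$. Similarly, the Gagliardo--Nirenberg inequality gives $\|(D\phi,F)\|_4\lesssim\cX_1^{1/2}$. With $Q_{\alpha\beta}=\Im(\overline{D_\alpha\phi}D_\beta\phi)$, we have
\begin{equation}\label{eq:wave}
 D^\mu D_\mu D_\alpha\phi=-2iF_{\mu\alpha}D^\mu\phi+iJ_\alpha\phi-\lambda D_\alpha(s\phi),\qquad \Box F_{\alpha\beta}=|\phi|^2F_{\alpha\beta}-2Q_{\alpha\beta}.
\end{equation}
Consider the modified energy
\[
 \cY=C_0+\tfrac12\|DD\phi\|_2^2+\sum_{\alpha<\beta}\Bigl(\tfrac12\|\partial F_{\alpha\beta}\|_2^2-2\int F_{\alpha\beta}Q_{\alpha\beta}\,\ud x\Bigr).
\]
The last integral is $O(\cX_1)$, so $\cY\simeq\cX_1^2$ if $C_0$ is large. In $\cY'$ the terms $Q\,\partial_tF$ cancel. What remains is bounded by
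\[
 \int|F||D\phi||DD\phi|\,\ud x+\cX_1\bigl\|(1+|\phi|^2)(D\phi,F)\bigr\|_2 .
\]
Therefore
\begin{equation}\label{eq:Y}
 |\cY'|\lesssim(1+\|F\|_4)\,\cY^{3/4}\lesssim\cY .
\end{equation}
In particular, $\cY$ varies by a bounded factor on each interval $I=[n,n+1]$.

We now improve the bound on $\|F\|_4$. Let $\Pi_\Lambda$ be the Littlewood--Paley projection to a dyadic frequency $\Lambda\ge1$. The current $J$ is bounded in $L^2+L^q$ for every $1\le q<2$, so that $\|\Pi_\Lambda J\|_2\lesssim\Lambda^{1/40}$. By Maxwell's equations, the magnetic field and the divergence free part of the electric field solve a half-wave system with source $J$, and their data are bounded in $L^2$. The Strichartz estimate
\[
 \|e^{it|\nabla|}\Pi_\Lambda h\|_{L^8_tL^4_x}\lesssim\Lambda^{3/8}\|h\|_2,
\]
see \cite{GV}, bounds their projections by $\Lambda^{2/5}$ in $L^8(I;L^4)$. The curl free part of the electric field equals $\pm\nabla\Delta^{-1}J_0$, and obeys a better bound. Together with Bernstein's inequality, this gives
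\[
 \|F\|_{L^8(I;L^4)}\lesssim1+\sum_\Lambda\min\bigl(\Lambda^{2/5},\Lambda^{-1/2}\cX_1(n)\bigr)\lesssim\cX_1(n)^{4/9}.
\]
By \eqref{eq:Y}, $\cY(n+1)\le\cY(n)+C\cY(n)^{35/36}$. Hence $\cY(n)\lesssim n^{36}$.

For $k\ge2$, differentiate \eqref{eq:wave} $k-1$ times. Every term on the right, commutators included, has at most one factor of the form $D^{k-1}(D\phi,F)$. Its $L^4$ norm is $\lesssim\cX_{k-1}^{1/2}\cX_k^{1/2}$. The remaining factors are of lower order, and are controlled by $\cX_{k-1}$ through Sobolev embedding. The energy inequality then gives $\cX_k(t)\lesssim1+\int_0^t\cX_{k-1}^C\cX_k^{1/2}$, and the lemma follows by induction.
\end{proof}

Thus all derivatives of $u$, $N$, $w$, and $f$ are polynomially bounded on $\R^{1+2}$. On unit balls we have
\begin{equation}\label{eq:interp}
 \|u\|_{C^k}\lesssim\|u\|_{L^2}^{1/2}\|u\|_{H^{2k+4}}^{1/2}.
\end{equation}
So rapid or exponential decay of $u$ in $L^2$ implies pointwise decay of the same type for all derivatives. By \eqref{eq:past} and \eqref{eq:ext},
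\begin{equation}\label{eq:known}
 w\text{ decays exponentially on }\{t\le0\}\cup\{|x|\ge2t\}.
\end{equation}

\section{Half-planes without radiation}\label{sec:silent}

From now on we fix an incoming pair. The goal of this section is the following statement.

\begin{prop}\label{prop:silent}
If $|c|<1$ and $c>c_+(e)$, then $u$ decays exponentially on $\{t\ge0,\ x\cdot e\ge ct\}$.
\end{prop}

We fix $c_1,c_2$ with $\max(-1,c_+(e))<c_1<c_2<c$. We also fix a radial function $\zeta\in C_c^\infty(\{|X|<1\})$ with $\int\zeta^2=1$.

\subsection{The stress of a small field}
The next lemma says that the stress is almost nonnegative on average. Only the energy is assumed to be small, so $\phi$ may have zeros.

\begin{lem}\label{lem:stress}
There is $\vartheta\in(0,1]$ with the following property. Let $B\subset\R^{1+2}$ be a ball with center $X_0$ and radius $\ell\ge1$, and let $\cE=\int_B\en\,\ud X$. Then for every covector $n$ of Euclidean length at most $6$,
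\[
 \int\zeta^2\Bigl(\frac{X-X_0}{\ell}\Bigr)T^{\mu\nu}n_\mu n_\nu\,\ud X\ge-C\bigl(\ell^{-1}+\ell^4\cE^{1/2}\bigr)^\vartheta\cE .
\]
\end{lem}

\begin{proof}
Since $|T|\lesssim\en$, we may assume that $\ell^4\cE\le1$. Choose a Euclidean Coulomb gauge on $B$, so that $\|A\|_{H^1(B)}\lesssim\ell\cE^{1/2}$. We have $\||\phi|-1\|_{H^1(B)}\lesssim\cE^{1/2}$, and so $\partial\phi=D\phi+iA\phi$ has $L^2$ norm $\lesssim\ell\cE^{1/2}$. By Poincar\'e's inequality, after a constant change of phase,
\[
 \|\eta\|_{H^1(B)}\lesssim\ell^2\cE^{1/2},\qquad\text{where }\eta:=\phi-1 .
\]
Define real $1$-forms $Y,W$ by $D\phi=-Y-iW$, and let $\Phi=(s,Y,W,F)$. By \eqref{eq:T}, $T^{\mu\nu}n_\mu n_\nu=q_n(\Phi)$ is exactly a quadratic form in $\Phi$ with constant coefficients. Consider the linear system
\begin{equation}\label{eq:first}
\begin{gathered}
 \ud s=MY,\qquad \ud Y=0,\qquad \partial^\mu Y_\mu=M\lambda s,\\
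 \ud W=MF,\qquad \ud F=0,\qquad \partial^\mu F_{\mu\nu}=MW_\nu,\qquad \partial^\mu W_\mu=0 .
\end{gathered}
\end{equation}
By \eqref{eq:YMH} and $D\phi=\ud\eta-iA-iA\eta$, the field $\Phi$ solves \eqref{eq:first} with $M=1$, up to two kinds of errors. The first kind consists of first derivatives of $A\eta$. The second is bounded pointwise by $(|A|+|\eta|)|\Phi|$. We estimate $A\eta$ in $L^2$, and the second kind in $L^{6/5}\subset H^{-1}(\R^3)$. It follows that $\Phi_0:=\zeta((X-X_0)/\ell)\Phi$ solves \eqref{eq:first} up to an error whose $H^{-1}$ norm is
\begin{equation}\label{eq:err}
 \lesssim\ell^{-1}\cE^{1/2}+\ell^4\cE .
\end{equation}

Let $S(p,M)$ be the symbol of \eqref{eq:first}, which is linear in $(p,M)$. Extend $q_n$ to a Hermitian form. We claim that $q_n\ge0$ on the kernel of $S(p,M)$ whenever $M\ge0$ and $(p,M)\ne0$. If $M>0$, we may scale to $M=1$. Then $Y=ips$ and $F=ip\wedge W$, with $(p\cdot p+\lambda)s=0$, $(p\cdot p+1)W=0$, and $p\cdot W=0$. Substitution gives
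\[
 q_n=(p\cdot n)^2\bigl(|s|^2+W\cdot\overline W\bigr).
\]
This is nonnegative, since $W$ is either zero or orthogonal to a timelike covector. If $M=0$, the kernel is trivial unless $p$ is null. In that case $s=0$, $Y=ap$, $W=a'p$, and $F=p\wedge\omega$ with $p\cdot\omega=0$. Then $q_n=(p\cdot n)^2(|a|^2+|a'|^2+\omega\cdot\overline\omega)\ge0$, and the claim is proved.

We apply \L ojasiewicz's inequality \cite[Corollary 2.6.7]{BCR}: if $g_1,g_2$ are continuous semialgebraic functions on a compact semialgebraic set, and $g_1$ vanishes wherever $g_2$ does, then $|g_1|\le C|g_2|^\vartheta$ for some $\vartheta\in(0,1]$. Take $g_1=\min(q_n(\Phi),0)$ and $g_2=|S(p,M)\Phi|$, on the set where $|(p,M)|=|\Phi|=1$, $M\ge0$, and $|n|\le6$. By homogeneity,
\[
 q_n(\Phi)\ge-C\bigl(\langle p\rangle^{-1}|S(p,1)\Phi|\bigr)^\vartheta|\Phi|^{2-\vartheta}
\]
for all $p$ and all complex vectors $\Phi$. Apply this to the Fourier transform of $\Phi_0$. Plancherel's theorem, H\"older's inequality, and \eqref{eq:err} finish the proof.
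\end{proof}

\subsection{A maximum principle for the energy}

\begin{lem}\label{lem:barrier}
On $\{t\ge0,\ x\cdot e\ge c_2t\}$, the field $u$ and its derivatives decay faster than any power of $|X|$.
\end{lem}

\begin{proof}
Define
\[
 \Psi(t,y)=\int(x\cdot e-y)_+\,\en(t,x)\,\ud x .
\]
This function is Lipschitz and nonincreasing in $y$. By \eqref{eq:ext}, $\Psi\lesssim t+\max(-y,0)$ for $t\ge1$, and $\Psi\lesssim e^{-\varepsilon(y-t)}$ for $y\ge t\ge 0$. Since $c_1>c_+(e)$, there are times $t_k\to\infty$ with $\Psi(t_k,c_1t_k)=o(t_k)$. For every constant $a$, conservation of $T$ gives
\begin{equation}\label{eq:Hess}
 (\partial_t+a\partial_y)^2\Psi=\int_{x\cdot e=y}T^{\mu\nu}n_\mu n_\nu,\qquad n=e\cdot\ud x-a\,\ud t .
\end{equation}
In particular, all second derivatives of $\Psi$ are bounded by a multiple of $\partial_y^2\Psi=\int_{x\cdot e=y}\en$. With $\ell=t^{1/20}$ and $\delta_0=\vartheta/80$, we set
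\[
 \Psi^\sharp(t,y)=\int\Psi(t+\ell t',\,y+\ell x'\cdot e)\,\zeta^2(X')\,\ud X',\qquad Z=C_1te^{-\omega},\qquad \omega=\frac{y-c_1t}{t^{1-\delta_0}} .
\]
We claim that $\Psi^\sharp\le Z$ for $t\ge T$, provided that first $T$ and then $C_1$ are chosen large.

By the bounds on $\Psi$, this inequality holds where $\omega\le4/\delta_0$, where $y\ge2t$, and at $t=T$. Suppose that it fails somewhere. Then, for small $\delta>0$ and large $k$, the function $\Psi^\sharp-Z-\delta t$ attains a positive maximum on $[T,t_k]\times\R$. By the choice of $t_k$, it does so at a point $(t,y)$ with $T<t<t_k$, $\omega>4/\delta_0$, and $y<2t$. At this point $Z\le\Psi^\sharp\lesssim t$, so that
\[
 h:=\partial_y^2Z=t^{2\delta_0-2}Z\lesssim t^{2\delta_0-1}.
\]
Here and below, the constants do not depend on $T$, $C_1$, or $\delta$.

\smallskip
\noindent\emph{The field is small near the maximum.}
The second difference of $\Psi^\sharp$ in $y$, with step $10\ell$, is at most that of $Z$, which is $\lesssim\ell^2h$. The second difference of $\Psi$ equals $\int(10\ell-|x\cdot e-y|)_+\en\,\ud x$. By finite speed of propagation, at each time within distance $\ell$ of $t$, the energy in $\{|x\cdot e-y|\le\ell\}$ is therefore $\lesssim\ell h$. Hence
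\begin{equation}\label{eq:slab}
 \int_{t-\ell}^{t+\ell}\int_{|x\cdot e-y|\le\ell}\en\,\ud x\,\ud t'\lesssim\ell^2h .
\end{equation}

\smallskip
\noindent\emph{Comparison of second derivatives.}
Let $a=c_1+(1-\delta_0)(y-c_1t)/t+t^{-\delta_0}$, evaluated at the maximum. This is the slope of the level curve of $Z$, and $|a|\le5$. A direct computation gives
\begin{equation}\label{eq:Zcon}
 (\partial_t+a\partial_y)^2Z=-\bigl(\delta_0(1-\delta_0)\omega-1+2\delta_0\bigr)t^{-2}Z\le-t^{-2}Z .
\end{equation}
In $(\partial_t+a\partial_y)^2\Psi^\sharp$, the terms containing derivatives of $\ell$ are $O(h\ell/t)$ by \eqref{eq:slab}. For the term with $\ell''$, one first integrates by parts, using that $X'\zeta^2(X')$ is the gradient of a function supported in the unit ball.

By \eqref{eq:Hess}, the remaining term equals $\ell^{-3}$ times the left-hand side of Lemma~\ref{lem:stress}, integrated over the line of centers $X_0=(t,x_0)$ with $x_0\cdot e=y$. By \eqref{eq:slab}, each of these balls satisfies $\ell^4\cE^{1/2}\lesssim\ell^5h^{1/2}\lesssim\ell^{-1}$, and the integral of $\cE$ over the line is $\lesssim\ell^3h$. Therefore
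\[
 (\partial_t+a\partial_y)^2\Psi^\sharp\ge-C\ell^{-\vartheta}h=-Ct^{-2\delta_0}\,t^{-2}Z .
\]
If $T$ is large, this and \eqref{eq:Zcon} give $(\partial_t+a\partial_y)^2(\Psi^\sharp-Z)>0$, which is impossible at a maximum. The claim follows.

By finite speed of propagation, $\Psi^\sharp(t,y)$ bounds the energy in $\{x\cdot e\ge y+3\ell\}$ at time $t$. So the energy in $\{x\cdot e\ge\frac12(c_1+c_2)t\}$ is $\lesssim\exp(-\varepsilon t^{\delta_0})$. We conclude by \eqref{eq:interp} and \eqref{eq:known}.
\end{proof}

\subsection{From rapid to exponential decay}
Let $\xi=x\cdot e-c_2t$. In this subsection all integrals are over $\{\xi>0,\ t>0\}$.

\begin{lem}\label{lem:Carl}
Let $M>0$. Let $h$ be a smooth real function supported in $\{t\ge1,\ \xi\le4t\}$, which decays rapidly on $\{\xi\ge0\}$ together with its derivatives. For $k\ge4$, put $\psi=k\log(\xi^2/t)$ and $G=e^\psi h$. Then, uniformly in $k$,
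\[
 k\int t^{-2}\bigl(|\partial G|^2+G^2\bigr)\lesssim\int e^{2\psi}|(\Box-M^2)h|^2+k^3\int\xi^{-4}G^2 .
\]
\end{lem}

\begin{proof}
Write $e^\psi(\Box-M^2)h=\mathcal SG+\mathcal AG$, where
\[
 \mathcal S=\Box+\partial^\mu\psi\,\partial_\mu\psi-M^2,\qquad \mathcal A=-2\partial^\mu\psi\,\partial_\mu-\Box\psi .
\]
On the support of $h$ we have $|\partial^j\psi|\lesssim k\xi^{-j}$ for $j\ge1$. Integration by parts gives
\[
 \int\mathcal SG\,\mathcal AG=\int2\,\partial_\mu\partial_\nu\psi\,\partial^\mu G\,\partial^\nu G+O(k^3\xi^{-4}G^2).
\]
The Hessian of $\psi$ is $kt^{-2}\ud t^2-2k\xi^{-2}\ud\xi^2$. With $\Xi=\partial^\mu\psi\,\partial_\mu G$, we obtain
\[
 \partial_\mu\partial_\nu\psi\,\partial^\mu G\,\partial^\nu G=\frac{k(\partial_tG)^2}{t^2}-\frac1{2k}\Bigl(\Xi-\frac kt\partial_tG\Bigr)^2\ge\frac{k(\partial_tG)^2}{4t^2}-\frac{3\Xi^2}{2k}.
\]
Since $2\Xi^2\le(\mathcal AG)^2+(\Box\psi)^2G^2$ and $k\ge3$, it follows that
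\[
 \int(\mathcal SG)^2+k\int t^{-2}(\partial_tG)^2\le\int(\mathcal SG+\mathcal AG)^2+Ck^3\int\xi^{-4}G^2 .
\]
Finally, pairing $\mathcal SG$ with $kt^{-2}G$ yields
\[
 k\int t^{-2}\bigl(|\nabla_xG|^2+M^2G^2\bigr)\le k\int t^{-2}(\partial_tG)^2+\int(\mathcal SG)^2+Ck^3\int\xi^{-4}G^2 .
\]
The last two inequalities prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:silent}]
By Lemma~\ref{lem:barrier} and $Pu=-\cN[u]$, there is $T\ge1$ such that $|Pu|\le t^{-2}(|u|+|\partial u|)$ for $\xi\ge0$ and $t\ge T$. Let $\tilde u=\chi u$, where the cutoff $\chi$ equals $1$ on $\{t\ge T+1,\ |x|\le2t\}$ and is supported in $\{t\ge T,\ |x|\le3t\}$. By \eqref{eq:known},
\[
 |P\tilde u|\le t^{-2}(|\tilde u|+|\partial\tilde u|)+Ce^{-\varepsilon t}\mathbf 1_{|x|\le3t}\qquad\text{for }\xi\ge0 .
\]
Apply Lemma~\ref{lem:Carl} to the components of $\tilde u$, and add. Since $e^\psi|\partial\tilde u|\le|\partial G|+Ck\xi^{-1}|G|$, the first term on the right can be absorbed for large $k$. For the finite quantities $I_k=\int t^{-2}(\xi^2/t)^{2k}|\tilde u|^2$, we obtain
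\[
 I_k\le Ck^2I_{k-1}+(Ck)^{2k}.
\]
By induction, $I_k\le(C'k)^{2k}$. Summing a power series gives $\int t^{-2}e^{\varepsilon\xi^2/t}|\tilde u|^2<\infty$ for some $\varepsilon>0$. On $\{x\cdot e\ge\frac12(c_2+c)t\}$ we have $\xi^2/t\gtrsim t$. The proposition now follows from \eqref{eq:interp} and \eqref{eq:known}.
\end{proof}

\section{Vanishing of the radiation amplitude}\label{sec:amp}

Every spacelike covector can be written as $b=\beta(e\cdot\ud x-c\,\ud t)$, with $\beta>0$, $|e|=1$, and $|c|<1$. We call $b$ \emph{silent} if $c>c_+(e)$. The function $c_+$ is upper semicontinuous. Indeed, if $|e'-e|\le\delta$, then
\[
 \{x\cdot e'\ge(c+2\delta)t\}\subset\{x\cdot e\ge ct\}\cup\{|x|\ge2t\},
\]
and \eqref{eq:ext} applies to the last set. Hence the silent covectors form an open set, and so does
\[
 \Omega:=\bigl\{b\text{ silent}:\ b(V_1)<0,\ b(V_2)<0,\ b(X)<\varrho(X)\text{ for all }X\ne0\bigr\}.
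\]

\begin{prop}\label{prop:amp}
Let $b\in\Omega$. Let $\tilde f$ be a linear combination of components of $f$ with a common mass $M\in\{1,\sqrt\lambda\}$. Then $e^b\tilde f$ is integrable, and
\[
 \int_{\R^{1+2}}e^{b(X)}\tilde f(X)\,\ud X=0\qquad\text{if }b\cdot b=M^2 .
\]
\end{prop}

\subsection{Division on the mass shell}
We say that $b$ is a \emph{weight} for $h$ if $e^bh$ decays exponentially on $\R^{1+2}$. The weights for $h$ form an open convex set. The transform $\widehat h(b+ia)=\int e^{b+ia}h\,\ud X$ is holomorphic in the tube over this set. It decays rapidly in $a$, locally uniformly in $b$.

\begin{lem}\label{lem:div}
Let $b$ be spacelike, $0<\tau<1$, and $M>0$. If $\tau b$ is a weight for $h$, and $b$ is a weight for $H=(\Box-M^2)h$, then $b$ is a weight for $h$.
\end{lem}

\begin{proof}
Write $b=\rho_0n_0$ with $\rho_0>0$ and $n_0\cdot n_0=1$. By convexity, the segment from $\tau b$ to $b$ consists of weights for $H$. So does a neighborhood of it of the form $O=\{\rho n:\rho\in I,\ n\in\Sigma\}$. Here $I\subset(0,\infty)$ is an open interval, and $\Sigma$ is a connected neighborhood of $n_0$ in $\{n\cdot n=1\}$. We take $\Sigma$ so small that $\rho n$ is a weight for $h$ whenever $n\in\Sigma$ and $\rho$ is close to $\tau\rho_0$. Over such points,
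\begin{equation}\label{eq:hat}
 \widehat H(p)=(p\cdot p-M^2)\,\widehat h(p).
\end{equation}

We claim that $\widehat H(p)=0$ for all $p\in O+i\R^3$ with $p\cdot p=M^2$. Fix $n\in\Sigma$. The point $p=\rho n+ia$ satisfies $p\cdot p=M^2$ exactly when $a\in n^\perp$ and $\rho=\rho(a):=(M^2+a\cdot a)^{1/2}$. The function $a\mapsto\widehat H(\rho(a)n+ia)$ is real analytic on $\{a\in n^\perp:\rho(a)\in I\}$. The plane $n^\perp$ is Lorentzian. Thus this set is star-shaped if $M\in I$, and otherwise it consists of two opposite regions, each lying between two hyperbolas. In either case, every component contains an open subset on which $\rho(a)$ is close to $\tau\rho_0$. There the function vanishes by \eqref{eq:hat}, and the claim follows.

The quadric $\{p\cdot p=M^2\}$ is nonsingular. So $G=\widehat H/(p\cdot p-M^2)$ is holomorphic on $O+i\R^3$, and it extends $\widehat h$. Up to sign, the denominator is a monic quadratic polynomial in the time component of $p$. For any holomorphic $G$ and monic quadratic $q$ in one variable, one has Malgrange's inequality $|G(0)|\le\delta^{-2}\max_{|z|=\delta}|qG|$. (To see this, replace each factor $z-z_j$ of $q$ by $\delta-\overline{z_j}z/\delta$, and use the maximum principle.) Hence $G$ decays rapidly in $a$, locally uniformly on $O$. By Fourier inversion and Cauchy's theorem,
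\[
 e^{b'(X)}h(X)=(2\pi)^{-3}\int e^{-ia(X)}G(b'+ia)\,\ud a\qquad\text{for all }b'\in O .
\]
So $e^{b'}h$ and its derivatives are bounded for all $b'$ near $b$. This means that $b$ is a weight for $h$.
\end{proof}

\subsection{The source in the different regions}\label{ss:regions}
Let $b_0$ be silent, with $-\sigma_*<b_0(V_j)\le0$ for $j=1,2$. For small $\delta>0$ we introduce the cones
\[
 \cC_-=\{b_0(X)\le-\delta|X|\},\qquad \cC_{\rm in}=\bigcup_{j}\{t\le0,\ \varrho_j\le\delta|t|\},\qquad \cC_{\rm out}=\bigcup_{j:\,b_0(V_j)=0}\{t\ge0,\ \varrho_j\le\delta t\},
\]
and we let $\cC_0$ be the closure of the rest of $\R^{1+2}$. Note that $\cC_{\rm out}$ is empty when both $b_0(V_j)$ are negative.

On $\cC_-$ the source $f$ is polynomially bounded, and on $\cC_{\rm in}$ we have \eqref{eq:past}. If $\delta$ is small, we conclude that
\begin{equation}\label{eq:easy}
 e^{\tau b_0}f\text{ decays exponentially on }\cC_-\cup\cC_{\rm in},\qquad 0<\tau\le1 .
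\end{equation}
For small $\delta$, the cone $\cC_0$ meets the lines $\R V_j$ only at the origin. Its part in $\{|x|\le2t\}$ lies in a half-space to which Proposition~\ref{prop:silent} applies. Together with \eqref{eq:known}, this shows that $u_1$, $u_2$, and $w$ decay exponentially on $\cC_0$. Outside a compact subset of $\cC_0$, we may therefore write
\[
 f=f_{\rm int}+f_{\rm rem},\qquad f_{\rm int}=\cN[u_1+u_2]-\cN[u_1]-\cN[u_2],\qquad f_{\rm rem}=\cN[u_1+u_2+w]-\cN[u_1+u_2].
\]
Recall that $\cN$ vanishes to second order at the origin. By Lemma~\ref{lem:tails}, there is $\varepsilon_0>0$ such that for all $k$,
\begin{equation}\label{eq:split}
 |\partial^kf_{\rm int}|\lesssim e^{-\varrho},\qquad |\partial^kf_{\rm rem}|\lesssim e^{-\varepsilon_0|X|}\sum_{j\le k+1}|\partial^jw| .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:amp}]
Since $b(-V_j)<\varrho(V_j)=\sigma_*$, we may use the above decomposition with $b_0=b$. The function $w$ is polynomially bounded on $\cC_-$ and decays exponentially elsewhere. So $\tau b$ is a weight for $w$ if $\tau>0$ is small.

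Suppose that $\tau b$ is a weight for $w$, with $\tau<1$. Let $\tau'=\min(1,\tau+\varepsilon_0/|b|)$, where $|b|$ is the Euclidean norm. By \eqref{eq:easy}, \eqref{eq:split}, and $b<\varrho$, the covector $\tau'b$ is a weight for $f$. By Lemma~\ref{lem:div}, it is a weight for $w$. After finitely many steps we find that
\begin{equation}\label{eq:weights}
 \text{every }b\in\Omega\text{ is a weight for }w\text{ and for }f .
\end{equation}
It remains to multiply $Pw=-f$ by $e^b$ and integrate by parts.
\end{proof}

Now let $b_0$ be as at the start of this subsection, and suppose in addition that $b_0\in\overline\Omega$. By \eqref{eq:weights}, $w$ has weights arbitrarily close to $b_0$. Thus \eqref{eq:split} shows that
\begin{equation}\label{eq:rem}
 e^{b_0}f_{\rm rem}\text{ decays exponentially on }\cC_0 .
\end{equation}

\section{Singularities of the amplitude and proof of the main results}\label{sec:proof}

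\subsection{The pole of a single vortex}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Existence was shown in Proposition~\ref{prop:in}. Suppose that $c_+(e)<v|e_1|$. By upper semicontinuity we may assume that $e_1e_2\ne0$. We take $e_1>0$; in the other case the roles of the two vortices are exchanged. Let
\[
 b_0=\beta\bigl(e_1(\ud x_1-v\,\ud t)+e_2\,\ud x_2\bigr),
\]
where $\beta>0$ is chosen so that $b_0\cdot b_0=m^2$. Then $b_0$ is silent, $b_0(V_1)=0$, and $b_0(V_2)<0$. In the rest frame of the first vortex, $b_0$ is a spatial covector of length $m$, so $b_0\le m\varrho_1$. Since $e_2\ne0$, this inequality is strict at all nonzero points where $\varrho_2=0$. Hence $b_0<\varrho$ away from the origin, and Subsection~\ref{ss:regions} applies. For small $\tau>0$, the covectors
\[
 b_\tau=(1+\tau^2/m^2)^{1/2}\,b_0-\tau\gamma(\ud t-v\,\ud x_1)
\]
belong to $\Omega$ and satisfy $b_\tau\cdot b_\tau=m^2$.

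Let a tilde denote the $s$-component if $\lambda\le1$, and the magnetic component in the rest frame of the first vortex if $\lambda>1$. This component has mass $m$, so $\int e^{b_\tau}\tilde f=0$ by Proposition~\ref{prop:amp}. By \eqref{eq:easy}, \eqref{eq:split}, and \eqref{eq:rem}, the part of the integral outside $\cC_{\rm out}$ stays bounded as $\tau\to0$.

On $\cC_{\rm out}$ we have $b_0\le m\delta t$. By Proposition~\ref{prop:silent} and Lemma~\ref{lem:tails}, $N$ and $N_2$ decay exponentially there, at a rate which does not deteriorate as $\delta$ decreases. So their contributions are also bounded if $\delta$ is small. It follows that $\int_{\cC_{\rm out}}e^{b_\tau}\tilde N_1$ stays bounded. By Lemma~\ref{lem:tails}, $\tilde N_1$ has a fixed sign, and Fatou's lemma gives
\[
 \int_{\cC_{\rm out}}e^{b_0}|\tilde N_1|\,\ud X<\infty .
\]
But this integrand is nonzero and invariant under translations along $V_1$, which is a contradiction.
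\end{proof}

\subsection{The resonance of the two tails}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
The reflection $x_2\mapsto-x_2$ maps incoming pairs to incoming pairs. So it suffices to treat $e=(0,1)$. Suppose that $c_+((0,1))<c_*$.

\smallskip
\noindent\emph{The resonant covectors.}
Let $\omega_1=\gamma(\ud x_1-v\,\ud t)$ and $\omega_2=-\gamma(\ud x_1+v\,\ud t)$. Then $\varrho_j^2=\omega_j(X)^2+x_2^2$ and $\omega_j\cdot\omega_j=1$. Moreover $\omega_1\cdot\omega_2=-\Lambda$, where $\Lambda=2\gamma^2-1>1$. For $\theta_1,\theta_2\in(0,\pi/2)$, put
\[
 n_j=\cos\theta_j\,\omega_j+\sin\theta_j\,\ud x_2,\qquad \nu_j=-\sin\theta_j\,\omega_j+\cos\theta_j\,\ud x_2,\qquad b_0=m(n_1+n_2).
\]
We have
\begin{equation}\label{eq:dots}
\begin{aligned}
 n_1\cdot n_2&=\sin\theta_1\sin\theta_2-\Lambda\cos\theta_1\cos\theta_2,\\
 \nu_1\cdot\nu_2&=\cos\theta_1\cos\theta_2-\Lambda\sin\theta_1\sin\theta_2,
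\end{aligned}
\end{equation}
as well as $b_0(V_1)=-\sigma_*\cos\theta_2$ and $b_0(V_2)=-\sigma_*\cos\theta_1$. By the Cauchy--Schwarz inequality, $b_0\le\varrho$. Equality holds exactly on the ray through the point $X_*$ defined by $x_2=1$ and $\omega_j(X_*)=\cot\theta_j$. This ray lies in the past, and it is not parallel to either worldline.

The product $n_1\cdot n_2$ has positive derivative in each of the angles. So the resonance condition
\begin{equation}\label{eq:res}
 b_0\cdot b_0=2m^2(1+n_1\cdot n_2)=\lambda
\end{equation}
defines a smooth curve. Since $\lambda<4$, we have $0<4-\lambda/m^2\le3$. Hence the curve contains the point $\theta_1=\theta_2=\theta$ given by $4\gamma^2\cos^2\theta=4-\lambda/m^2$. At this point
\[
 b_0=-v\sqrt{4m^2-\lambda}\;\ud t+\sqrt{\lambda+v^2(4m^2-\lambda)}\;\ud x_2,
\]
which is a positive multiple of $\ud x_2-c_*\,\ud t$. By our assumption, $b_0$ is silent on an arc of the curve \eqref{eq:res}.

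\smallskip
\noindent\emph{The coupling does not vanish.}
Let $X\to\infty$ with $X/|X|\to X_*/|X_*|$. Then $\ud r_j\to n_j$, and the unit angular covector of the $j$th vortex tends to $\pm\nu_j$, with a sign that does not depend on the angles. By \eqref{eq:Ns} and Lemma~\ref{lem:tails},
\begin{equation}\label{eq:asym}
 f_{\rm int}^s=(\Theta+o(1))K(r_1)K(r_2),\qquad \Theta=\kappa_1\kappa_2(4\lambda+2m^2n_1\cdot n_2)\pm2\mu_1\mu_2\,\nu_1\cdot\nu_2 .
\end{equation}
If $\kappa_1\kappa_2\ne0$, then $m^2=\lambda$, and \eqref{eq:res} says that $n_1\cdot n_2=-\frac12$. So on the curve \eqref{eq:res} we have, in all cases,
\[
 \Theta=3\lambda\kappa_1\kappa_2\pm2\mu_1\mu_2\,\nu_1\cdot\nu_2 .
\]
For $\lambda<1$ the second term is absent, and $\Theta\ne0$. For $\lambda\ge1$ we have $\mu_1\mu_2\ne0$, and we claim that $\nu_1\cdot\nu_2$ is not constant on any arc. Otherwise, by \eqref{eq:dots} and $\Lambda>1$, both $\cos\theta_1\cos\theta_2$ and $\sin\theta_1\sin\theta_2$ would be constant on it. Then $\cos(\theta_1\pm\theta_2)$ would be constant, and the arc would be a point. We may therefore fix $(\theta_1,\theta_2)$ such that \eqref{eq:res} holds, $b_0$ is silent, and $\Theta\ne0$.

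\smallskip
\noindent\emph{Divergence of the amplitude.}
Replace $\theta_1$ by $\theta_1+\tau$, and let $b_\tau=m_\tau(n_1+n_2)$, where $m_\tau>0$ is chosen so that $b_\tau\cdot b_\tau=\lambda$. For small $\tau>0$ we have $m_\tau<m$, because $n_1\cdot n_2$ has increased. Thus $b_\tau\le(m_\tau/m)\varrho$, and so $b_\tau\in\Omega$. Proposition~\ref{prop:amp} gives
\[
 \int e^{b_\tau}f^s\,\ud X=0 .
\]
We use the cones of Subsection~\ref{ss:regions} for $b_0$, with $\delta$ so small that $X_*$ is an interior point of $\cC_0$. By \eqref{eq:asym}, there are a narrow cone $\cC_*\subset\cC_0$ around $X_*$ and a radius $L$ such that, on $\cC_*\cap\{|X|\ge L\}$, the function $f^s_{\rm int}$ has a fixed sign and satisfies
\[
 |f_{\rm int}^s|\gtrsim|X|^{-1}e^{-\varrho}.
\]
Outside $\cC_*$ we have $\varrho-b_0\gtrsim|X|$. So by \eqref{eq:easy}, \eqref{eq:split}, and \eqref{eq:rem}, all other contributions to the integral stay bounded as $\tau\to0$. Fatou's lemma now yields
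\[
 \int_{\cC_*\cap\{|X|\ge L\}}|X|^{-1}e^{b_0(X)-\varrho(X)}\,\ud X<\infty .
\]
However, $b_0-\varrho$ is Lipschitz and vanishes on the ray through $X_*$. It is therefore bounded on the unit neighborhood of this ray, and the integral diverges. This contradiction proves the theorem.
\end{proof}

\subsection{Final states}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $\mathfrak m$ be a final state. By \eqref{eq:ext}, it is supported in the closed unit disc, and its mass is the total energy $\gamma(M_{d_1}+M_{d_2})$. By the definition of the front speed,
\[
 c_+(e)\le\max\{\xi\cdot e:\ \xi\in\operatorname{supp}\mathfrak m\}.
\]
So by Theorem~\ref{thm:main}(i), the convex hull of $\operatorname{supp}\mathfrak m$ contains $(v,0)$ and $(-v,0)$. By Theorem~\ref{thm:main}(ii), it also contains a point off the horizontal axis. This proves (i).

For (ii), suppose that $\mathfrak m$ has the form \eqref{eq:pure}. One of the velocities $\xi_k$ has first component at least $v$, and another has first component at most $-v$. Since $M_d\ge M_1$ for all $d\ne0$, these two terms have mass at least $2\gamma M_1$, which is the total energy. Hence there are no other terms, and the two velocities are $(\pm v,0)$. Up to this point the argument is valid for every $\lambda>0$. For $\lambda<4$, the conclusion contradicts (i).
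\end{proof}

\end{document}
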